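\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\dd}{\mathfrak d}
\newcommand{\oK}{\overline K}
\newcommand{\oM}{\overline M}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Mean curvature flow in a slab]{Mean curvature flow in a slab: convexity of forward limits and dynamical stability of flying wings}
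\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study weak mean curvature flows in a slab of $\R^{n+1}$ that start from two sheets joined along an edge of arbitrary shape and topology. We first locate the edge at all times, up to a bounded error, by an explicit formula. Next we prove, without assuming mean convexity or graphicality, that every forward limit is convex and that all singularities after a bounded time are spherical or cylindrical. Finally we determine, in every dimension, which convex translators in slabs are dynamically stable modulo translations. They are exactly those whose asymptotic cone is simplicial.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A family of hypersurfaces $M_t\subset\R^{n+1}$ is a mean curvature flow when its normal velocity is its mean curvature vector. If $M_t=M+tv$, then $M$ is a translator with velocity $v$. Throughout, $n\ge2$.

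By work of Wang \cite{Wang} (see also \cite{BLL}), a convex ancient solution that is not static sweeps out either all of space or a slab. The first case is now well understood. Bamler and Lai \cite{BL} classified the ancient flows whose blowdown is a round cylinder, and in their theorem convexity is a conclusion. In the second, collapsed, case the blowdown is a double plane and carries much less information. The convex examples include the ancient pancake \cite{BLT1}, the $\Delta$-wings and their higher dimensional analogues \cite{BLT2,HIMW,Wang}, and the solutions built from polytopes in \cite{BLT3}. See \cite{MSS} for recent rigidity results without convexity, and for further references.

A translator is dynamically stable if its perturbations flow back to it. Such results are due to Clutterbuck, Schn\"urer and Schulze \cite{CSS} for the bowl and to Wang and Wo \cite{WW} for the grim reaper. Park \cite{Park} proved stability modulo translations for asymptotically cylindrical translators under bounded mean convex perturbations, and for graphical translators in slabs of $\R^3$ under bounded convex perturbations. His method needs a classification of the possible limits, and he leaves translators over higher dimensional slabs open. For the grim hyperplane the question is also raised in \cite{dLR}.

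We approach this problem by describing the large time behavior of a general class of flows in a slab. Write points as $(y,z)\in\R^n\times\R$, normalize the slab to be $S=\{|z|<\pi/2\}$, and put $g(z)=-\log\cos z\in[0,\infty]$. The dimensional constant $R_n$ below is fixed in Section \ref{sec:edge}.

\begin{definition}\label{def:plate}
Let $A\ge1$, let $Z\subset\mathbf Z^n$ be nonempty, and let $d=\dist(\cdot,Z)$. A properly embedded, locally Lipschitz hypersurface $M_0\subset\overline S$ is an \emph{$A$-plate with hole set $Z$} if the following hold.
\begin{enumerate}
\item[(P1)] $\mathcal H^n(M_0\cap B)\le Ar^n$ for every ball $B$ of radius $r>0$.
\item[(P2)] $R_n\le d(y)\le A(1+g(z))$ for all $(y,z)\in M_0$.
\item[(P3)] Over $\{d>A\}$, $M_0$ consists of two graphs $z=\pm(\pi/2-f^\pm(y))$ with $f^\pm\le1$ and $|Df^\pm|\le A/d$.
\end{enumerate}
A \emph{plate} is an $A$-plate for some $A$.
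\end{definition}

Thus $M_0$ is absent near $Z$ and follows the two walls of the slab far from $Z$. The set $Z$ is arbitrary. Over $\{R_n\le d\le A\}$ nothing is required except the area bound. The evolution of a plate may become singular and need not be unique. Our results hold for every weak flow in the sense of Section \ref{sec:prelim}.

The first result locates the edge. Define
\begin{equation}\label{eq:u}
u(y)=-2\log\sum_{\xi\in Z}\frac{e^{-|y-\xi|/2}}{(1+|y-\xi|)^{(n-1)/2}}.
\end{equation}

\begin{theorem}\label{thm:edge}
There is $C=C(n,A)$ such that every flow starting from an $A$-plate satisfies the following for all $t>0$.
\begin{enumerate}
\item[(i)] $M_t$ has no point over $\{u<t-C\}$.
\item[(ii)] Over $\{u>t+C\}$ the flow is smooth of multiplicity one, and consists of two graphs $z=\pm(\pi/2-f^\pm)$ with $0\le f^\pm\le Ce^{-(u-t)/C}$ and $|Df^\pm|\le1$.
\end{enumerate}
\end{theorem}

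\begin{remark}
In particular, a nonempty compact plate becomes extinct at time $\max u+O(1)$, where the error depends only on $n$ and $A$. For a round plate of radius $L$ this is $L-(n-1)\log L+O(1)$, in agreement with the asymptotics of the pancake in \cite{BLT1}.
\end{remark}

The second result says that the flow becomes convex at the scale of the slab.

\begin{theorem}\label{thm:convex}
Let $\M_j$ be flows starting from $A$-plates, let $t_j\to\infty$, and let $y_j\in\R^n$ be arbitrary. Then a subsequence of $M_{j,t+t_j}-(y_j,0)$ converges to the empty flow, to the static flow $\partial S$, or to a convex ancient solution sweeping out $S$. The convergence is smooth, with multiplicity one, before the limit becomes extinct.

Moreover, there is $T=T(n,A)$ such that every singularity after time $T$ of a flow starting from an $A$-plate is a multiplicity one round sphere or cylinder.
\end{theorem}

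\begin{corollary}\label{cor:ancient}
A nonempty ancient flow is a convex solution sweeping out $S$ if and only if, for some $A$, it passes through $A$-plates at a sequence of times tending to $-\infty$.
\end{corollary}

\begin{remark}
The convexity theorems of Huisken and Sinestrari \cite{HS}, White \cite{W03}, and Spruck and Xiao \cite{SX} all assume mean convexity. Theorem \ref{thm:convex} and Corollary \ref{cor:ancient} assume no curvature condition, and are collapsed counterparts of the convexity statements in \cite{BL}.
\end{remark}

We now return to stability. A \emph{flying wing} is a convex translator $\oM=\partial\oK$ whose flow sweeps out $S$. Up to similarity, these are all the nonflat convex translators that are not entire. The velocity $v$ lies in $\R^n\cong\R^n\times\{0\}$, and so does the asymptotic cone
\[
\cC=\{a:\ \oK+a\subset\oK\}.
\]
We call $\oM$ \emph{simplicial} if $\cC=\{y:\theta_i\cdot y\le0,\ 1\le i\le k\}$ with $\theta_1,\dots,\theta_k$ linearly independent.

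\begin{theorem}\label{thm:stab}
Let $\oM=\partial\oK$ be a flying wing with velocity $v$ and asymptotic cone $\cC$.
\begin{enumerate}
\item[(i)] Suppose that $\oM$ is simplicial. Let $M_t$ be any flow starting from a plate whose hole set satisfies
\begin{equation}\label{eq:cone}
\dist(y,Z)=\dist(y,\R^n\setminus\cC)+o(|y|)\quad\text{as }|y|\to\infty.
\end{equation}
Then there is $p(t)=tv+o(t)$ such that $M_t-p(t)\to\oM$ locally smoothly as $t\to\infty$.
\item[(ii)] Suppose that $\oM$ is not simplicial. For every $\varepsilon>0$ there is a convex body $K_0$ with $\oK+\varepsilon v\subset K_0\subset\oK-\varepsilon v$ whose flow $K_t$ has the following properties. The bodies $K_t-tv$ converge to a convex translator, but no sequence of translates of $K_{t_j}$ with $t_j\to\infty$ converges to $\oK$.
\end{enumerate}
\end{theorem}

\begin{remark}
The boundary of a convex body lying between two translates of $\oK$ is a plate satisfying \eqref{eq:cone}; see Section \ref{sec:stab}. Hence a flying wing is stable modulo translations under the bounded convex perturbations of \cite{Park} \emph{if and only if} it is simplicial. Part (i) allows much more. The edge may be displaced by a sublinear amount, and the perturbation may have infinite topology.
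\end{remark}

\begin{remark}
Grim hyperplanes are simplicial, and so is every flying wing in $\R^3$. For $n\ge3$ both types occur \cite{BLT3}. The rotationally symmetric wings of \cite{BLT2} are not simplicial, so they are dynamically unstable, although like all graphical translators they are linearly stable. We do not treat perturbations that leave the slab, or that violate the slope bound in (P3).
\end{remark}

\subsection*{Outline of the proof strategy}
Formally, the edge of a plate moves in $\R^n$ with speed one plus its mean curvature. If $u$ is its arrival time, then $U=e^{-u/2}$ nearly solves $\Delta U=U/4$, which suggests \eqref{eq:u}. This Hopf--Cole ansatz for forced mean curvature motion, and the associated measures on the sphere, come from the work of Monneau, Roquejoffre and Roussier-Michon \cite{MRR} on travelling graphs; see also \cite{RR} for bistable fronts. The difficulty is that the ansatz has errors of order one where different parts of the edge collide, and these errors must not accumulate. We overcome this with an explicit inner barrier, and with a localized maximum principle for a thickened projection of the flow. The constructions borrow ideas from \cite{ESS,FM}.

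By Theorem \ref{thm:edge}, the edge of a forward limit lies within bounded distance of a convex hypersurface. To improve this to convexity we first use the sliding method, as in \cite{BH}. The limit may be singular, so we replace the strong maximum principle by Ilmanen's localized avoidance principle. This works because a fixed ball meets only the two smooth sheets at earlier times. Sliding gives mean convexity. We then minimize the ratio of the least principal curvature to the mean curvature, as in \cite{W03}, with an induction on the dimension spanned by the normals of the edge. Possible singularities are handled by \cite{BL}.

Stability then reduces to a uniqueness statement, also proved by sliding. Instability follows by using translates of the wing as barriers, in the way Treibergs \cite{Tr} used translated hyperboloids.

Section \ref{sec:prelim} collects the results that we quote. Theorems \ref{thm:edge}, \ref{thm:convex} and \ref{thm:stab} are proved in Sections \ref{sec:edge}, \ref{sec:convex} and \ref{sec:stab}. Corollary \ref{cor:ancient} is proved in Section \ref{sec:stab}.

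\section{Notations and preliminaries}\label{sec:prelim}

A \emph{flow} is a unit-regular, cyclic mod $2$, integral $n$-dimensional Brakke flow in $\R^{n+1}$ with bounded area ratios. We write $\M$ for the flow and for its spacetime support, and $M_t$ for the time slices of the support. The flow \emph{starts from} $M_0$ if its measure is $\mathcal H^n|_{M_0}$ at $t=0$ and is continuous there. Smooth embedded flows with bounded area ratios are examples, as are the flows given by elliptic regularization \cite{Ilm}. By Huisken's monotonicity formula, (P1) bounds the area ratios at all later times by $C(n)A$.

A point is \emph{regular} if the flow is smooth with multiplicity one near it. A sequence of flows with uniformly bounded area ratios subconverges to a flow. The supports converge, and the convergence is smooth near regular points of the limit \cite{Ilm,SW,W05,W09}. Flows that are initially a positive distance apart remain so \cite{W24}. In particular a flow starting in $\overline S$ stays there.

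For a smooth function $\psi$ on spacetime with $D\psi\ne0$, put
\[
\N[\psi]=\psi_t-\Delta\psi+\frac{D^2\psi(D\psi,D\psi)}{|D\psi|^2}.
\]

\begin{lemma}[Barrier property \cite{AS,HW,Ilm}]\label{lem:test}
Let $(x_0,t_0)\in\M$, with $t_0$ later than the initial time.
\begin{enumerate}
\item[(i)] Every earlier slice $M_{t_0-s}$ has a point within $\sqrt{2ns}$ of $x_0$.
\item[(ii)] Suppose that the restriction of $\psi$ to $\M\cap\{t\le t_0\}$ has a local minimum at $(x_0,t_0)$. If $D\psi\ne0$ there, then $\N[\psi]\le0$. If $D\psi=0$, then $\psi_t$ is at most the sum of the positive eigenvalues of $D^2\psi$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Localized avoidance]\label{lem:avoid}
Let $\M,\M'$ be disjoint on $[t-N,t]$, where $N\ge1$, and let $x\in M_t$. If the parts of $M_{t-N}$ and $M'_{t-N}$ in $B(x,\sqrt{4nN})$ are at distance at least $c$, then $\dist(x,M'_t)\ge\min\{1,c/(4nN)\}$.
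\end{lemma}

Indeed, by Ilmanen's theorem \cite[Appendix C]{CCMS}, the distance between the two flows at time $t-N+s$ in the metric $(4nN-|\cdot-x|^2-2ns)_+^{-2}g_{\mathrm{Eucl}}$ is nondecreasing in $s$.

\begin{lemma}[Pseudolocality {\cite[Theorem 1.5, Remarks 1.6]{INS}}]\label{lem:pseudo}
There are $\varepsilon_0,\delta_0>0$, depending on $n$ and the area ratios, with the following property. Let $L\ge10$. Suppose that a flow in $B(y,L/\delta_0)\times\R$, supported in $\overline S$, starts from a graph with Lipschitz constant at most $\varepsilon_0$. Then over $B(y,L)$ it is a smooth multiplicity one graph with slope at most $1$ for $0<t<L^2$.
\end{lemma}

At a regular point with $H\ne0$ we choose the orientation with $H>0$ and set
\[
\kappa=k_1/H,
\]
where $k_1$ is the least principal curvature. By the strong maximum principle \cite[Appendix]{W03}, $\kappa$ cannot attain a negative minimum over a backward parabolic neighborhood at the center of that neighborhood.

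A point is \emph{cylindrical} if it has a multiplicity one tangent flow $\mathbf S^{n-k}\times\R^k$ with $0\le k\le n-1$. It is \emph{tame} if it is regular or cylindrical. We use the following consequence of the mean convex neighborhood theorem and its uniform version.

\begin{theorem}[Bamler--Lai {\cite[Theorems 1.11 and 1.15]{BL}}]\label{thm:BL}
Near a cylindrical point $X\in\M$, the slices $M_t$ are the level sets of a continuous function. If $\M_j\to\M$ and $\M_j\ni X_j\to X$, then $X_j$ is tame for large $j$. If the $X_j$ are regular, then $\liminf\kappa(X_j)\ge0$.
\end{theorem}

Finally, a closed convex set $K$ with nonempty interior has a unique convex evolution, which respects inclusion and is smooth as long as it has interior \cite{ADS}. If $\partial K$ is connected, every flow starting from $\partial K$ is this evolution. Its support is forced by comparison with the dilates of $K$ about an interior point, and its multiplicity by the constancy theorem and unit regularity.

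\section{Location of the edge}\label{sec:edge}

This section proves Theorem \ref{thm:edge}. The two bounds on the position of the flow are Propositions \ref{prop:inner} and \ref{prop:outer}. Regularity of the sheets is established last.

For $\xi\in Z$ write $r=|\xi-y|$ and $\theta=(\xi-y)/r$, and let $\chi(r)=r+(n-1)\log(1+r)$. Then
\[
w:=-u=2\log\sum_\xi e^{-\chi(r)/2}.
\]
Counting lattice points gives
\begin{equation}\label{eq:ud}
|u-d|\le C_n\log(2+d).
\end{equation}
For any function of the form $W=2\log\sum_\xi e^{\phi_\xi/2}$, let $\av{\cdot}$ denote the average over $\xi$ with weights $e^{(\phi_\xi-W)/2}$. Then
\begin{equation}\label{eq:avg}
DW=\av{D\phi},\qquad D^2W+\tfrac12DW\otimes DW=\av{D^2\phi+\tfrac12D\phi\otimes D\phi}.
\end{equation}
For $\phi=-\chi(r)$ and $r\ge1$ we have
\begin{equation}\label{eq:chi}
D\phi=\chi'\theta,\quad D^2\phi=-\chi''\theta\otimes\theta-\frac{\chi'}r(I-\theta\otimes\theta),\quad \Delta\phi+\frac{|D\phi|^2-1}2=O(r^{-2}).
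\end{equation}

\begin{lemma}\label{lem:w}
Put $b=|Dw|$, and $\nu=Dw/b$ if $b\ne0$. Where $d$ exceeds a dimensional constant, we have $b\le3/2$ and
\[
\Delta w=\frac{1-b^2}2+O(d^{-2}),\qquad D^2w\ge-\frac Cd,\qquad w_{\nu\nu}\ge-\frac{C|1-b|}d-\frac C{d^2}.
\]
\end{lemma}

\begin{proof}
Combine \eqref{eq:avg} and \eqref{eq:chi}, noting that $D^2w\ge\av{D^2\phi}$. For the last inequality use $\chi''\le0$ and $\av{1-(\theta\cdot\nu)^2}\le2\av{1-\theta\cdot\nu}=2(1-b)+O(1/d)$.
\end{proof}

\begin{proposition}[Inner bound]\label{prop:inner}
On $M_T$, for every $T\ge0$, we have $u(y)-T\le C(1+g(z))$, where $C=C(n,A)$.
\end{proposition}

\begin{proof}
We use only the inequality $d\le A(1+g)$ on $M_0$, which survives enlarging $Z$. By a limiting argument we may therefore assume that $Z$ contains all lattice points outside some ball.

Let $\Lambda=2A$, and let $K=K(n,A)$ be large. For $0\le t\le T$ define
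\[
\varepsilon=(1+t)^{-2}+(1+T-t)^{-2},\qquad R=-\log\varepsilon,\qquad k=K+K\int_0^t\varepsilon .
\]
Then $|R'|\le2\sqrt\varepsilon$ and $k\le3K$. Also $R\ge-\log2$, and $R\le0$ at $t=0$ and $t=T$. On $S\times[0,T]$ set
\begin{gather*}
\ell=\log(1+e^{R-g}),\qquad a=R+\Lambda\log(1+e^{g-R}),\\
F=t+a+k-\max_{|y'-y|\le\ell}u(y').
\end{gather*}
It suffices to prove that $F>0$ on $\M$, since $a\le\Lambda g+C$ at time $T$.

The set $\{F\le0\}$ is compact in $S\times[0,T]$. On $M_0$ we have $\ell\le1$, $a\ge\Lambda g$ and $u(y')\le2d(y)+C$, so $F>0$ there. If the claim fails, Lemma \ref{lem:test}(i) gives a point $(y_1,z_1,t_1)\in\M$ with $t_1>0$ at which $F=0$, such that $F\ge0$ on $\M\cap\{t\le t_1\}$. Let $y'=y_1-\ell e$, with $|e|\le1$, realize the maximum. The smooth function
\[
\psi=t+a+k+w(y-\ell e)\ge F
\]
has a local minimum on $\M\cap\{t\le t_1\}$ at this point. Since $u(y')\ge t_1+K-1$, Lemma \ref{lem:w} applies at $y'$, and $d(y')^{-2}\le4\varepsilon$. Below, $w$ and its derivatives are evaluated at $y'$, and the constants $C$ do not depend on $K$. Put
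\[
\alpha=\frac{\varepsilon}{\varepsilon+\cos z},\qquad q=(\Lambda-b)\alpha,\qquad p=b+q,\qquad \sigma=\tan^2z .
\]
Regarding $\ell,a,\alpha$ as functions of $(g,R)$, we have $\ell_R=-\ell_g=1-\alpha$, $a_g=1-a_R=\Lambda\alpha$ and $\alpha_g=\alpha(1-\alpha)$.

Suppose first that $b\ne0$. Maximality of $y'$ forces $e=\nu$. Hence
\[
D\psi=(b\nu,\,p\tan z),\qquad \psi_t=1+K\varepsilon+R'(1-p).
\]
The orthogonal complement of $D\psi$ is spanned by $\nu^\perp\subset\R^n$ and $V=(p\tan z\,\nu,-b)$, and
\[
D^2\psi(V,V)=\Lambda^2\alpha^2\sigma\,w_{\nu\nu}+b^2\big(p(1+\sigma)+q(1-\alpha)\sigma\big).
\]
Using $1-\Delta w=b+\frac12(1-b)^2+O(\varepsilon)$, we obtain
\begin{multline*}
\N[\psi]=K\varepsilon+O(\varepsilon)+\frac{(1-b)^2}2+R'(1-b-q)\\
+\Big(1-\frac{\Lambda^2\alpha^2\sigma}{b^2+p^2\sigma}\Big)w_{\nu\nu}+\frac{bq\Lambda\alpha\sigma}{b^2+p^2\sigma}-\frac{b^2q}{b^2+p^2\sigma}.
\end{multline*}
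Since $p\ge\Lambda\alpha$, the coefficient of $w_{\nu\nu}$ lies in $[0,1]$, so that term is at least $-\frac18(1-b)^2-C\varepsilon$. Since $p\ge b$, the last fraction is at most $q\cos^2z\le\Lambda\varepsilon$. Call the preceding fraction $P$. If $b\ge1/2$, then $P\ge q^2\sin^2z/(2\Lambda^2)$, because $p\le\Lambda$ and $q\le\Lambda\alpha$. Thus for all $b$,
\[
q^2\le C\big(P+(1-b)^2+\varepsilon\big).
\]
By Young's inequality, $|R'(1-b-q)|\le P+\frac18(1-b)^2+C\varepsilon$. Therefore $\N[\psi]\ge(K-C)\varepsilon>0$, contrary to Lemma \ref{lem:test}.

Now suppose that $b=0$. Then $\psi_t\ge1+K\varepsilon-C\sqrt\varepsilon$ and $D\psi=(0,\Lambda\alpha\tan z)$. If $z_1\ne0$, then $\N[\psi]=\psi_t-\Delta w>0$. If $z_1=0$, then $D^2\psi=\operatorname{diag}(D^2w,\Lambda\alpha)$ with $\alpha\le\varepsilon$. Its positive eigenvalues sum to at most $\frac12+C\sqrt\varepsilon<\psi_t$. Both cases contradict Lemma \ref{lem:test}.
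\end{proof}

For the opposite bound we pass to $\R^n$. Let $\delta=(t+10)^{-2}$ and
\[
P(s,t)=(1+\delta)e^{-s}-\delta e^{-s/3}.
\]
As $s$ runs from $0$ to $\frac32\log(1+1/\delta)$, $P$ decreases from $1$ to $0$ with $P_s<0$. So $P(\gamma,t)=\cos z$ defines a smooth function $\gamma(z,t)\ge0$ for $|z|\le\pi/2$. It is increasing in $|z|$, satisfies $\gamma(z,0)<7$, and tends to $g(z)$ as $t\to\infty$. Define the closed set
\[
\E=\{(y',t):\ |y'-y|\le\gamma(z,t)\text{ for some }(y,z)\in M_t\}.
\]

\begin{lemma}\label{lem:shadow}
Let $\Phi$ be smooth. Suppose that its restriction to $\E\cap\{t\le t_0\}$ has a local maximum at $(y_0,t_0)$, where $t_0>0$ and $D\Phi\ne0$. Then at this point, with $\nu=D\Phi/|D\Phi|$,
\[
\Phi_t\ge\Delta\Phi-\Phi_{\nu\nu}+(1-\delta)|D\Phi|.
\]
\end{lemma}

\begin{proof}
Put $Y=\delta e^{-\gamma/3}$ and $Q=-P_s=P+\frac23Y\le\frac98$. Then $P_{ss}=Q+\frac29Y=P+\frac89Y$ and $P_t\le\frac15Y$. Differentiating $P(\gamma,t)=\cos z$ gives
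\begin{equation}\label{eq:gamma}
\frac{\gamma_{zz}}{1+\gamma_z^2}-\gamma_t=\frac1Q\Big(P_{ss}-P_t-\frac{(P_{ss}-P)Q^2}{1+Q^2-P^2}\Big)\ge1-\tfrac89YQ\ge1-\delta .
\end{equation}

Near $(y_0,t_0)$ write $\{\Phi\le\Phi(y_0,t_0)\}=\{y\cdot\nu\le\zeta(y^\perp,t)\}$, where $y^\perp$ is the projection to $\nu^\perp$. At the given point $D\zeta=0$ and
\[
\Delta\zeta-\zeta_t=(\Phi_t-\Delta\Phi+\Phi_{\nu\nu})/|D\Phi|.
\]
Choose $(y_1,z_1)\in M_{t_0}$ with $|y_0-y_1|\le\gamma(z_1,t_0)$. Local maximality on this ball gives $y_0=y_1+\gamma\nu$. Hence $\psi=y\cdot\nu+\gamma(z,t)-\zeta(y^\perp,t)$ has a local maximum on $\M\cap\{t\le t_0\}$ at $(y_1,z_1,t_0)$. Lemma \ref{lem:test}, applied to $-\psi$, and \eqref{eq:gamma} give $0\le\N[\psi]\le\Delta\zeta-\zeta_t-(1-\delta)$.
\end{proof}

\begin{proposition}[Outer bound]\label{prop:outer}
If $R_n$ is large enough, then $t-u(y)\le C(n)$ on $\E$.
\end{proposition}

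\begin{proof}
Let $\Gamma=\Gamma(n)$ be large, and take $R_n=\Gamma^4+8$. In Steps 1--3 the constants $c,C$ depend only on $n$, and $o(\cdot)$ refers to $\Gamma\to\infty$, uniformly in everything else.

Initially $d\ge\Gamma^4+1$ on $\E$. By Lemma \ref{lem:test}(i), each point of $\E$ with $t>0$ is a limit of earlier points of $\E$. So Lemma \ref{lem:shadow}, with $\Phi=-|y-\xi|$, excludes a first contact with $\overline B(\xi,\Gamma^4)$. Thus $d>\Gamma^4$ on $\E$.

\emph{Step 1: a localized potential.} Fix $T$, and let $\Theta$ be the supremum of $t+w$ on $\E\cap\{t\le T\}$. It is finite by \eqref{eq:ud}. Choose a point $(y_*,t_*)$ of this set with $t_*+w(y_*)\ge\Theta-1$. By covering the sphere with caps, we find a unit vector $\omega_*$ such that the terms with $|\theta-\omega_*|\le\Gamma^{-3/2}$ make up a fraction at least $\Gamma^{-C}$ of the sum \eqref{eq:u} at $y_*$. Put $y_\circ=y_*-16\Gamma^3\omega_*$, and define
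\begin{gather*}
s=|y-y_\circ|,\qquad\omega=\frac{y-y_\circ}s,\qquad q=|\theta-\omega|^2,\qquad\rho=\frac{rs}{r+s},\\
X=r+s-|\xi-y_\circ|,\qquad\beta=r^{-1/4}+s^{-1/4},\\
\Psi=\beta X+\Gamma(s^{-1/4}-r^{-1/4}),\qquad\phi=-\chi(r)-\Psi,\qquad W=2\log\sum_\xi e^{\phi/2}.
\end{gather*}
We work where $d\ge\Gamma^4$ and $s\ge\Gamma^3$. There $\rho\ge\Gamma^3/2$, and $\beta$ is comparable to $\rho^{-1/4}$. From $|\xi-y_\circ|^2=(r+s)^2-rsq$ we get
\begin{equation}\label{eq:X}
\tfrac12\rho q\le X\le\rho q.
\end{equation}
It follows that
\[
W\le w+1-\Gamma s^{-1/4},\qquad W(y_*)\ge w(y_*)-\tfrac12\Gamma^{1/4}-C\log\Gamma .
\]

For small $\eta>0$, maximize
\[
\Phi=t-2\int_0^t\delta+W(y)-\eta\sqrt{1+|y|^2}
\]
over $\E\cap\{t\le T,\ s\ge\Gamma^3\}$. The maximum is attained, and it is at least $\Theta-\frac34\Gamma^{1/4}$. Consequently, at the maximum point, $s>\Gamma^3$, the distance $d$ is bounded independently of $\eta$, and
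\begin{equation}\label{eq:Ww}
W\ge w-\Gamma^{1/4}.
\end{equation}
If $t=0$ there, then $\Theta\le C+\Gamma^{1/4}$, and we are done.

Let $\rho_-=\min_\xi\rho\le d$. We claim that \eqref{eq:Ww} implies
\begin{equation}\label{eq:claim}
|DW-\omega|\le\tfrac12,\qquad G:=\Delta W-W_{\nu\nu}+|DW|-1\ge c\rho_-^{-5/4},
\end{equation}
where $\nu=DW/|DW|$. If $t>0$, then Lemma \ref{lem:shadow} gives $G\le O(\eta)$, because $D^2W$ is bounded. For small $\eta$ this contradicts \eqref{eq:claim}. It remains to prove the claim.

\emph{Step 2: the weights.} Let $\av\cdot$ be the average associated with $W$, and put
\[
J=\beta q+\Gamma\beta/\rho=o(1).
\]
We show that
\begin{equation}\label{eq:J}
\av J\ge c\rho_-^{-5/4},\qquad\av{q^2}=o(\av J).
\end{equation}
By \eqref{eq:Ww}, the weight of $\xi$ for $W$ is at most $\exp(\Gamma^{1/4}-\beta X/2)$ times its weight for $w$. The terms with $r>2d$ therefore have total weight at most $\exp(\Gamma^{1/4}-d/4)\le\frac12$. The others have $\rho\le2\rho_-$, which proves the first assertion.

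If $q\le\rho^{-1/3}$, then $q^2=o(\beta q)$. Otherwise $\beta X\ge c\rho^{5/12}$ by \eqref{eq:X}. Since $\Gamma^{1/4}\le C\rho_-^{1/12}$, the latter terms have total weight at most $\exp(-c\rho_-^{5/12})=o(\av J)$. This proves the second assertion.

\emph{Step 3: proof of \eqref{eq:claim}.} We have $DX=\omega-\theta$, so $-\theta\cdot DX=q/2$. Also $|D\beta|\le\beta/(4\rho)$. With \eqref{eq:X} this yields
\[
-\theta\cdot D\Psi\ge\frac{\beta q}4+\frac\Gamma4\Big(r^{-5/4}+s^{-5/4}\big(1-\tfrac q2\big)\Big)\ge cJ .
\]
Similarly, $|D\Psi|\le2\beta\sqrt q+\Gamma\beta/\rho$ and $|D^2\Psi|\le C\beta/\rho$. Hence
\[
r^{-2}+|D\Psi|^2+|D^2\Psi|=o(J).
\]
As $D\phi=\chi'\theta-D\Psi$, Jensen's inequality and \eqref{eq:J} give $|DW-\omega|^4=o(\av J)$. This proves the first part of \eqref{eq:claim}, and shows that $|\nu-\omega|^4=o(\av J)$. Next, by \eqref{eq:avg},
\[
G=\Big\langle\Delta\phi+\frac{|D\phi|^2-1}2-\phi_{\nu\nu}-\frac{(1-\phi_\nu)^2}2\Big\rangle .
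\]
By \eqref{eq:chi} and the estimates above, the first three terms sum to at least $-\chi'\theta\cdot D\Psi-o(J)\ge cJ$. Since $1-\theta\cdot\nu=\frac12|\theta-\nu|^2$,
\[
(1-\phi_\nu)^2\le C\big(q^2+|\nu-\omega|^4+r^{-2}+|D\Psi|^2\big).
\]
The right side has average $o(\av J)$. Thus $G\ge c\av J$, and \eqref{eq:claim} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
Part (i) follows from Proposition \ref{prop:outer}. By Proposition \ref{prop:inner}, over $\{u-t\ge C\}$ the flow lies within $Ce^{-(u-t)/C}$ of the walls. There it splits into an upper flow and a lower flow, and we must show that each is a single graph.

Take $L$ large, put $\tau=L^2/2$, and then take $C_0$ large. We prove by induction on $m$ that at time $m\tau$, over $\{u-m\tau\ge C_0\}$, each part is a multiplicity one graph with slope at most $\varepsilon_0$. For $m=0$ this follows from (P3) and \eqref{eq:ud}.

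Suppose that $u(y)-(m+1)\tau\ge C_0$. Since $|Du|\le2$ in this region and $2L/\delta_0\le\tau$, the induction hypothesis holds on $B(y,L/\delta_0)$. Lemma \ref{lem:pseudo} shows that both parts are smooth graphs of slope at most $1$ over $B(y,L)$ up to time $(m+1)\tau$. At that time $|D^2f^\pm|\le C/L$ on $B(y,L/2)$ by \cite{EH}. As $f^\pm$ is bounded, interpolation gives $|Df^\pm(y)|\le CL^{-1/2}\le\varepsilon_0$. This closes the induction, and proves (ii) with $C\ge C_0+\tau$.
\end{proof}

\section{Convexity of forward limits}\label{sec:convex}

This section proves Theorem \ref{thm:convex}. We first record the properties that a forward limit inherits from Section \ref{sec:edge}, and then show that they force convexity.

For a nonzero finite measure $\mu$ on $\mathbf S^{n-1}$ define
\[
u_\mu(y)=-2\log\int e^{\theta\cdot y/2}\,d\mu(\theta),\qquad\dd(y,t)=u_\mu(y)-t .
\]
We call $\dd$ the \emph{depth}. By \eqref{eq:avg}, $u_\mu$ is concave, $-\Delta u_\mu\le\frac12$, and $-Du_\mu$ lies in the convex hull of $\supp\mu$. Covering the sphere by finitely many caps $\{\theta\cdot\omega\ge\frac12\}$ gives
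\begin{equation}\label{eq:drop}
\min_{\overline B(y,r)}u_\mu\le u_\mu(y)-r/2+C_n .
\end{equation}

\begin{definition}
The class $\X=\X(A)$ consists of the pairs $(\M,\mu)$, where $\M$ is a flow defined for all $t\in\R$ (it may become empty) with area ratios at most $A$, and the following hold.
\begin{enumerate}
\item[(X1)] $\M\subset S\times\R$, and $g(z)/A-A\le\dd\le A(1+g(z))$ on $\M$.
\item[(X2)] Over $\{\dd>A\}$ the flow is regular and consists of two graphs $z=\pm(\pi/2-f^\pm)$, its \emph{sheets}, with $f^\pm\le1$ and $|Df^\pm|\le1$.
\end{enumerate}
\end{definition}

We write $f$ for either of $f^\pm$. By (X1), $f$ has a positive lower bound where the depth is bounded. By interior estimates, $f$ and its derivatives tend to zero uniformly as $\dd\to\infty$.

If $(\M_j,\mu_j)\in\X$ and the points $(y_j,t_j)$ have bounded depth, then the flows $\M_j-(y_j,0,t_j)$ subconverge to a member of $\X$. Its measure is the limit of $e^{(\theta\cdot y_j+t_j)/2}\mu_j$. We call it a \emph{limit along} $(y_j,t_j)$.

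\begin{lemma}\label{lem:limits}
In the setting of Theorem \ref{thm:convex}, let $u_j$ be the function \eqref{eq:u} for $\M_j$. If $u_j(y_j)-t_j$ is bounded, then every subsequential limit belongs to $\X(A')$, where $A'=A'(n,A)$. Its measure is a limit of
\[
\sum_{\xi\in Z_j}e^{(t_j-\chi(|\xi-y_j|))/2}\,\delta_{(\xi-y_j)/|\xi-y_j|}.
\]
\end{lemma}

\begin{proof}
These measures have masses bounded above and below. By \eqref{eq:ud}, $\dist(y_j,Z_j)\to\infty$. Hence $u_j(y_j+\cdot)-t_j\to u_\mu$ locally uniformly along a subsequence. Theorem \ref{thm:edge} gives (X2), and Proposition \ref{prop:inner} gives the upper bound in (X1). Since $\gamma\to g$, Proposition \ref{prop:outer} and \eqref{eq:drop} give $g/2\le\dd+C$ on the limit. In particular the limit lies in the open slab.
\end{proof}

The main step is the following Liouville theorem.

\begin{theorem}\label{thm:liouville}
Every flow in $\X$ is a smooth convex solution of multiplicity one until it becomes extinct, and all its points are tame.
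\end{theorem}

We need three lemmas. The first is a maximum principle on the sheets.

\begin{lemma}\label{lem:mp}
Let $t_0\le\infty$. Let $\varphi$ be bounded and continuous on $\{\dd\ge B,\ t\le t_0\}$, and a viscosity subsolution of $\varphi_t=a^{ij}\varphi_{ij}+b^i\varphi_i$ where $\dd>B$, with $0\le(a^{ij})\le I$ and $|b|\le\frac14$. If $\varphi\le0$ on $\{\dd=B\}$ and $\varphi\to0$ uniformly as $\dd\to\infty$, then $\varphi\le0$.
\end{lemma}

\begin{proof}
We have $\dd_t-a^{ij}\dd_{ij}-b^i\dd_i\le-\frac14$. So for $0<\eta\ll\varepsilon$ the function $\varphi+\varepsilon\dd-\eta\sqrt{1+|y|^2+t^2}$ attains its maximum over $\{B\le\dd\le B',\ t\le t_0\}$ where $\dd=B$ or $\dd=B'$. Let $\eta\to0$, then $\varepsilon\to0$, then $B'\to\infty$.
\end{proof}

We apply this to the difference of two sheets. We also apply it to $-(k_1+\lambda H)/|\nu_z|$, where $\lambda$ is a constant and $\nu_z$ is the last component of the unit normal. By Simons' identity, this function is a subsolution of $\partial_t-\Delta_{M_t}-2\nabla\log|\nu_z|\cdot\nabla$. In both cases the drift, in graph coordinates, tends to zero as the depth grows. Fix $A_1>A+1$ so that Lemma \ref{lem:mp} applies at depth at least $A_1$.

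Now let $(\M,\mu),(\M',\mu)\in\X$ have the same measure. Let $e\in\R^n$ and $h\ge0$ satisfy
\begin{equation}\label{eq:eh}
\theta\cdot e+h>0\quad\text{on }\supp\mu .
\end{equation}
For $\lambda>0$ put $\M^\lambda=\M'-\lambda(e,0,h)$. Denote its sheets by $f^\lambda$. Its depth $\dd^\lambda(y,t)=\dd(y+\lambda e,t+\lambda h)$ satisfies
\begin{equation}\label{eq:dl}
\dd-C\lambda\le\dd^\lambda\le\dd-c\lambda .
\end{equation}
Call $\lambda$ \emph{good} if $\M\cap\M^\lambda=\emptyset$ and $f^\lambda>f$ on $\{\dd^\lambda\ge A_1\}$, for both sheets.

\begin{lemma}[Sliding]\label{lem:slide}
At least one of the following holds.
\begin{enumerate}
\item[(a)] Every $\lambda>0$ is good.
\item[(b)] There are $\lambda>0$, $t_0\in\R$, and limits of $\M$ and $\M'$ along a common sequence, for which one sheet satisfies $f^\lambda=f$ on $\{\dd^\lambda>A_1,\ t\le t_0\}$.
\end{enumerate}
If $\M'=\M$, then (a) holds.
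\end{lemma}

\begin{proof}
Lemma \ref{lem:mp} and the strong maximum principle show that $f^\lambda>f$ on $\{\dd^\lambda=A_1\}$ implies $f^\lambda>f$ on $\{\dd^\lambda\ge A_1\}$. So $\lambda$ is good provided that
\begin{equation}\label{eq:good}
f^\lambda>f\text{ on }\{\dd^\lambda=A_1\},\qquad\M\cap\M^\lambda\cap\{\dd^\lambda\le A_1\}=\emptyset .
\end{equation}
For large $\lambda$ the first condition holds, since $f^\lambda$ is bounded below there while $f$ is small by \eqref{eq:dl}. The second also holds. At a common point, (X1) for $\M^\lambda$ bounds $g$, and then (X1) for $\M$ bounds $\dd$, contradicting \eqref{eq:dl}.

Let $\lambda_*\ge0$ be the least number such that all $\lambda>\lambda_*$ are good. Assume that $\lambda_*>0$ and that (b) fails. Then for each $B'$ there is $c_1>0$ such that
\begin{equation}\label{eq:gap}
f^\lambda-f\ge c_1\quad\text{on }\{A_1+1\le\dd^\lambda\le B'\},\quad\text{for }\lambda_*\le\lambda\le\lambda_*+1 .
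\end{equation}
Otherwise a limit would satisfy $f^\lambda\ge f$ with equality at an interior point, and the strong maximum principle would give (b).

Fix $B$ so that $\dd^\lambda\le A_1$ implies $\dd\le B-1$ when $\lambda\le\lambda_*$. Let $(x,t)\in\M$ have depth at most $B$. Choose $N$ so large that
\[
N-\sqrt{4nN}\ge A+A_1+1+C(\lambda_*+1),
\]
with $C$ as in \eqref{eq:dl}. At time $t-N$, the ball $B(x,\sqrt{4nN})$ lies over a region of the form in \eqref{eq:gap}. In this ball the slices of $\M$ and $\M^\lambda$ are therefore a definite distance apart. Lemma \ref{lem:avoid} gives $c_2>0$, independent of $(x,t)$ and $\lambda$, such that
\begin{equation}\label{eq:dist}
\dist(x,M^\lambda_t)\ge c_2\quad\text{for }\lambda_*<\lambda\le\lambda_*+1 .
\end{equation}

Let $\eta>0$ be small, let $\lambda\in[\lambda_*-\eta,\lambda_*]$, and put $\lambda'=\lambda_*+\eta$. Suppose that $(x,t)\in\M\cap\M^\lambda$ has depth $\dd\le B-1$. At time $t-(\lambda'-\lambda)h$, the flow $\M^{\lambda'}$ has a point within $2\eta|e|$ of $x$. By Lemma \ref{lem:test}(i), $\M$ has a point within $\sqrt{4n\eta h}$ of $x$ at the same time. This contradicts \eqref{eq:dist}. So the second condition in \eqref{eq:good} holds for all $\lambda\ge\lambda_*-\eta$. The first follows by continuity in $\lambda$, since $f^\lambda-f$ cannot vanish on $\{\dd^\lambda=A_1\}$. This contradicts the choice of $\lambda_*$, and proves the dichotomy.

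If $\M'=\M$, then (b) would make a sheet of the limit constant along a sequence $(y,t)-m\lambda(e,h)$, $m\in\mathbf N$. The depth tends to infinity along it, so this contradicts $f>0$ and $f\to0$.
\end{proof}

Take $\M'=\M$ and $(e,h)=(0,1)$. We see that the slices $M_t$ are pairwise disjoint. Near a regular point the flow is thus strictly monotone, and the strong maximum principle gives $H\ne0$. So $\kappa$ is defined at every regular point of every flow in $\X$. For $\lambda\ge0$ and $t_0\le\infty$, Lemma \ref{lem:mp} gives
\begin{equation}\label{eq:wing}
\kappa\ge-\lambda\text{ over }\{\dd=A_1,\ t\le t_0\}\ \Longrightarrow\ \kappa\ge-\lambda\text{ over }\{\dd\ge A_1,\ t\le t_0\}.
\end{equation}

Call $\mu$ \emph{directed} if there is $e\in\R^n$ with $\theta\cdot e>0$ on $\supp\mu$.

\begin{lemma}\label{lem:directed}
If $(\M,\mu)\in\X$ and $\mu$ is directed, then $\M$ is regular everywhere and has bounded curvature. Each $M_t$ is a graph in the direction $e$ over $S\cap e^\perp$.
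\end{lemma}

\begin{proof}
By Lemma \ref{lem:slide} with $h=0$, the projection along $e$ from $M_t$ to $S\cap e^\perp$ is injective. By (X1) it is proper, locally uniformly in $t$. For almost every $t$, the odd multiplicity part of the flow is a cycle mod $2$. Its projection is a top dimensional cycle in $S\cap e^\perp$, and is nonzero because the sheets project onto an open set. So the projection is onto for almost every $t$, and hence for every $t$.

Thus $\M$ is the graph of a continuous function. By Lemma \ref{lem:test}, this function is a viscosity solution of graphical mean curvature flow, so it is smooth \cite{ES}. By the constancy theorem the multiplicity is constant on almost every slice, and by (X2) it is one. Unit regularity makes every point regular. The same applies to all limits of $\M$, so the curvature is bounded where the depth is bounded. Elsewhere it is bounded by the interior estimates for the sheets.
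\end{proof}

We also need an observation about limits with $\mu$ fixed. Let $y^\parallel$ denote the projection of $y$ to the linear span of $\supp\mu$. The function $u_\mu$ depends only on $y^\parallel$. Suppose that $|y_j^\parallel|\to\infty$ and $y_j^\parallel/|y_j^\parallel|\to\omega$. Then the normalized measures $e^{\theta\cdot y_j/2}\mu$ concentrate where $\theta\cdot\omega$ is largest. Hence the measure $\mu_\infty$ of a limit along $(y_j,t_j)$ satisfies
\begin{equation}\label{eq:face}
\supp\mu_\infty\subset\{\theta\in\supp\mu:\theta\cdot\omega=m\},\qquad m=\max_{\supp\mu}\theta\cdot\omega .
\end{equation}
If $m\ne0$, then $\mu_\infty$ is directed. If $m=0$, its support spans a space of smaller dimension.

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
\emph{Step 1: it suffices to find $t_0$ such that, for $t<t_0$, all points are tame and $\kappa\ge0$ at the regular ones.}

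For $x\in S$, let $\tau(x)$ be the time at which $x\in M_t$ if this happens before $t_0$, and let $\tau(x)=t_0$ otherwise. By (X1), $\tau$ is lower semicontinuous. Where $\tau<t_0$, it is smooth with $D\tau\ne0$ near regular points, and continuous near cylindrical points by Theorem \ref{thm:BL}. So $\tau$ is continuous.

By stratification \cite{W97}, the singular points before $t_0$ project to a subset of $S$ of dimension at most $n-1$. A dense set of segments therefore misses them. The inequality $\kappa\ge0$ means that $D^2\tau\le0$ on $D\tau^\perp$. So along such a segment $\tau''\le C|\tau'|$ locally, wherever $\tau<t_0$. By Gronwall's inequality, $\tau$ has no interior minimum on the segment below both endpoint values. By continuity, the sets $K_t=\{\tau\ge t\}$ are convex. They are closed in $\R^{n+1}$, since the sheets sweep out a neighborhood of the walls as $t\to-\infty$. Lemma \ref{lem:test}(i) gives $M_t=\partial K_t$ for $t<t_0$.

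For very negative $t$, the body $K_t$ has interior and is not a slab, so its boundary is connected. By the last paragraph of Section \ref{sec:prelim}, $\M$ is the smooth convex solution until it becomes extinct.

Its blowdown is a double plane and it is not self-similar, so its Gaussian densities are less than $2$. A tangent flow is a limit of boundaries of convex sets. If the limiting sets had empty interior, the tangent flow would be a double plane, which is excluded. So it is a smooth convex shrinker of multiplicity one, and hence a plane, sphere or cylinder \cite{CM}. Thus all points are tame.

\emph{Step 2: directed measures.} Consider all flows in $\X$ whose measure is supported in $\supp\mu$. They are smooth by Lemma \ref{lem:directed}, and the family is closed under limits. Suppose that the infimum of $\kappa$ over this family is negative. By \eqref{eq:wing}, there is a minimizing sequence of bounded depth. A limit along it attains the infimum, contradicting the strong maximum principle. So Step 1 applies.

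\emph{Step 3: general measures.} We use induction on the dimension of the span of $\supp\mu$. Let $\mathcal Y$ be the set of flows in $\X$ with measure exactly $\mu$. By \eqref{eq:face}, Step 2 and the induction hypothesis, the theorem holds for every limit of flows in $\mathcal Y$ along a sequence with $|y_j^\parallel|\to\infty$. When the span is a line, only the case $m\ne0$ occurs, which starts the induction.

There is $t_0$ such that all flows in $\mathcal Y$ are tame for $t\le t_0$. If not, take non-tame points with $t_j\to-\infty$. They have bounded depth by (X1) and (X2), so $|y_j^\parallel|\to\infty$. After translation they subconverge to a tame point. This contradicts Theorem \ref{thm:BL} if that point is cylindrical, and local regularity if it is regular.

Suppose that the infimum of $\kappa$, over regular points of flows in $\mathcal Y$ with $t\le t_0$, is negative or $-\infty$. By \eqref{eq:wing}, take a minimizing sequence of bounded depth. If $y_j^\parallel$ is unbounded, a subsequence converges after translation to a tame point of a convex flow. Then $\liminf\kappa\ge0$, by smooth convergence or by Theorem \ref{thm:BL}, which is a contradiction.

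If $y_j^\parallel$ is bounded, then so is $t_j$. Translating by $y_j-y_j^\parallel$ preserves $\mathcal Y$. We obtain a limit in $\mathcal Y$ and a limit point with $t\le t_0$, which is tame. By Theorem \ref{thm:BL} it is not cylindrical. So it is regular and attains the infimum, again contradicting the strong maximum principle. Step 1 finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Pass to a subsequence along which $u_j(y_j)-t_j$ converges in $[-\infty,\infty]$. The functions $u_j$ are uniformly Lipschitz. If the limit is $-\infty$ or $+\infty$, Theorem \ref{thm:edge} shows that the flows converge to the empty flow or to $\partial S$, respectively. Otherwise Lemma \ref{lem:limits} and Theorem \ref{thm:liouville} apply.

If no $T(n,A)$ existed, there would be non-tame points of flows from $A$-plates at times $t_j\to\infty$. After translation they would subconverge to a tame point. As in Step 3, this is impossible.
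\end{proof}

\section{Dynamical stability of flying wings}\label{sec:stab}

This section proves Theorem \ref{thm:stab}. We first check that convex ancient solutions are themselves plates.

\begin{lemma}\label{lem:convexplate}
Let $\partial K_t$ be a convex ancient solution sweeping out $S$, and let $\Omega_t$ be the projection of $K_t$ to $\R^n$. Then $\partial K_t$ is an $A(n)$-plate with hole set $\{\xi\in\mathbf Z^n:\dist(\xi,\Omega_t)\ge R_n\}$.
\end{lemma}

\begin{proof}
We have $\Omega_t\ne\R^n$, since otherwise $K_t$ would be a static slab. Over the interior of $\Omega_t$, the boundary consists of graphs $z=\pm(\pi/2-f^\pm)$ with $f^\pm$ convex and $0\le f^\pm\le\pi$. Put $\rho=\dist(y,\partial\Omega_t)$ for $y\in\Omega_t$. Convexity gives (P1), $d\le\rho+C$ and $|Df|\le\pi/\rho$. So it is enough to prove
\begin{equation}\label{eq:decay}
f(y,t)\le Ce^{-\rho/(2n)}\quad\text{for }\rho>2 .
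\end{equation}

If $\theta\cdot y\le c$ on $K_{t-s}$, comparison with a grim hyperplane of width $2\pi$ gives $\theta\cdot y+2g(z/2)\le c+1-s/2$ on $K_t$. Hence $\Omega_{t-s}\supset B(y,\rho-1+s/2)$. Since $f$ is convex, it satisfies $f_t\le\Delta f$. On $\{|x|\le\rho-2+s/2,\ 0\le s\le N\}$ we compare $f(y+x,t-s)$ with the supersolution
\[
\pi\sum_{i,\pm}\exp\Big(\frac{\pm x_i}{2\sqrt n}-\frac{\rho-2+s/2}{2n}\Big)+f(y,t-N)+\frac{2\pi}N\sqrt{1+|x|^2+2n(N-s)} .
\]
The sum dominates $f$ on the lateral boundary. The other two terms dominate $f$ at $s=N$, by convexity. Evaluate at $x=0$, $s=0$, and let $N\to\infty$. Since $f(y,t-N)\to0$, we obtain \eqref{eq:decay}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ancient}]
One implication is Lemma \ref{lem:convexplate}. For the other, apply Theorem \ref{thm:convex} to the flow started at the given times. The limit is the flow itself. It is not empty, and it is not $\partial S$ because plates have holes.
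\end{proof}

Let $\oM=\partial\oK$ be a flying wing. By Lemma \ref{lem:convexplate} it is a plate, and \eqref{eq:cone} holds because the blowdown of $\Omega_0$ is $\cC$. By \eqref{eq:decay}, the same is true of the boundary of any convex body between two translates of $\oK$.

Applying Lemma \ref{lem:limits} along $(t_jv,t_j)$, we see that the translating flow belongs to some $\X(A)$, with a measure $\mu$. By (X1), $u_\mu(y+tv)-t$ is bounded for $t\in\R$, whenever $(y,z)\in\oM$. Moreover,
\[
\{u_\mu>A\}\times\{0\}\subset\oK\subset\{u_\mu\ge-A\}\times\R .
\]
These two facts give
\begin{equation}\label{eq:mu}
\theta\cdot v=-1\text{ on }\supp\mu,\qquad\cC=\{a:\ \theta\cdot a\le0\text{ on }\supp\mu\}.
\end{equation}
So $\supp\mu$ lies on a round sphere, possibly a point, in the hyperplane $\{\theta\cdot v=-1\}$. Its points therefore generate exactly the extreme rays of the polar cone of $\cC$. It follows that $\cC$ determines $\supp\mu$, and that
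\[
\oM\text{ is simplicial}\iff\supp\mu\text{ is a linearly independent set}.
\]

\begin{lemma}[Uniqueness]\label{lem:unique}
Let $\oM$ be simplicial, with $\supp\mu=\{\theta_1,\dots,\theta_k\}$. If $(\M',\mu')\in\X(A')$ and $\supp\mu'=\supp\mu$, then $M'_t=\oM+tv+a$ for some $a\in\R^n$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:directed} and Theorem \ref{thm:liouville}, $\M'$ is a convex graph in the direction $v$ with bounded curvature. We follow Park's use of Hamilton's Harnack inequality \cite{Ham,Park}. The height over a fixed point is convex in $t$, and by (X1) it differs from $|v|t$ by a bounded amount. So this difference is constant, and $M'_t=\partial K'+tv$ for a convex body $K'$, whose asymptotic cone is also $\cC$.

The numbers $c_i=\sup_{\oK}\theta_i\cdot y$ and $c_i'=\sup_{K'}\theta_i\cdot y$ are finite by (X1). By linear independence we can translate $K'$ so that $c'_i=c_i$ for all $i$. After enlarging $A$, both flows belong to $\X(A)$ with the measure $\mu$. Apply Lemma \ref{lem:slide} with $(e,h)=(0,1)$.

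Suppose that (b) holds. Since both flows translate, we may take the sequence to be $(y_j,0)$. Then $\max_i\theta_i\cdot y_j$ is bounded. Pass to a subsequence and relabel so that $\theta_1\cdot y_j$ is bounded. By linear independence, a bounded change of $y_j$ arranges that $\theta_1\cdot y_j=0$ and $y_j\in\cC$. Then
\[
\oK\subset\oK-y_j\subset\{\theta_1\cdot y\le c_1\},
\]
and likewise for $K'$. The limit bodies $L$ and $L'$ therefore both satisfy $\sup\theta_1\cdot y=c_1$. But by (b), $\partial L$ and $\partial L'+\lambda v$ share an open set, so they coincide by analyticity. This gives $c_1=c_1-\lambda$, a contradiction.

Hence (a) holds, and $K'+\lambda v\subset\oK$ for all $\lambda>0$. Thus $K'\subset\oK$. Exchanging the two flows gives equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}(i)]
By \eqref{eq:mu}, the ball $\overline B(v,1)$ lies in $\cC$. It meets $\partial\cC$ only at the points $v+\theta_i$, and $v+\theta_i$ is interior to the $i$th face. Fix a small $\varepsilon>0$. Let $u_i$ be defined as in \eqref{eq:u}, with the sum restricted to $Z\cap B(t(v+\theta_i),\varepsilon t)$. By \eqref{eq:cone} and \eqref{eq:ud},
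\[
u_i(y)-t=-\theta_i\cdot(y-tv)+o(t)\quad\text{uniformly on }B(tv,\varepsilon t/4).
\]
The $\theta_i$ are independent. Brouwer's theorem, applied in $tv+\operatorname{span}\{\theta_i\}$, gives $p_0(t)=tv+o(t)$ with $u_i(p_0(t))=t$ for all $i$.

For every $\varepsilon'>0$ there is $c>0$ such that, for large $t$, the points of $Z$ outside the balls $B(t(v+\theta_i),\varepsilon't)$ are at distance at least $(1+c)t$ from $p_0(t)$. Hence the measures in Lemma \ref{lem:limits}, formed at $(p_0(t),t)$, converge to $\sum_i\delta_{\theta_i}$.

By Lemma \ref{lem:unique}, every subsequential limit of $M_t-p_0(t)$ is a translate $\oM+a$, and the convergence is smooth. Since $\oM$ is invariant in the directions orthogonal to all $\theta_i$, we may take $a\in\operatorname{span}\{\theta_i\}$. Then (X1) confines $a$ to a fixed compact set. Choose $a(t)$ in this set so that $M_t-p_0(t)-a(t)$ is closest to $\oM$ in a metric for local Hausdorff convergence. The function $p=p_0+a$ has the required properties.
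\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}(ii)]
Now $\supp\mu$ is linearly dependent. So there is $\varphi\in C_c^\infty(\R^n)$, as small as we like in $C^2$, that does not agree on $\supp\mu$ with any linear function. Put $\Lambda=\sup|D^2\varphi|$. For $\eta\in\supp\mu$, the first part of \eqref{eq:mu} provides vectors $a^\pm_\eta$ such that
\[
a_\eta^\pm\cdot\theta=\varphi(\eta)+D\varphi(\eta)\cdot(\theta-\eta)\pm\Lambda(1-\theta\cdot\eta)\quad\text{for }\theta\in\supp\mu .
\]
Since $1-\theta\cdot\eta=\frac12|\theta-\eta|^2$, Taylor's theorem gives, for small $\varphi$,
\[
-\varepsilon\le a^-_\eta\cdot\theta\le\varphi(\theta)\le a^+_\eta\cdot\theta\le\varepsilon\quad\text{on }\supp\mu .
\]
The two middle inequalities are equalities at $\theta=\eta$. By \eqref{eq:mu},
\begin{equation}\label{eq:order}
\oK+a\subset\oK+a'\iff a\cdot\theta\le a'\cdot\theta\text{ on }\supp\mu .
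\end{equation}

Define $K_0=\bigcap_\eta(\oK+a^+_\eta)$. By \eqref{eq:order}, $K_0$ contains every $\oK+a^-_\eta$ and lies between $\oK+\varepsilon v$ and $\oK-\varepsilon v$. Comparison with the translating barriers gives
\[
\oK+a_\eta^-\subset K_t-tv\subset K_0\quad\text{for all }\eta\in\supp\mu,\ t\ge0 .
\]
Flowing the second inclusion further shows that $K_t-tv$ decreases in $t$. By interior estimates it converges to a convex body $K_\infty$ bounded by a translator. If $K_\infty=\oK+a$, then \eqref{eq:order} at $\theta=\eta$ gives $a\cdot\eta=\varphi(\eta)$ for all $\eta\in\supp\mu$. This contradicts the choice of $\varphi$, so $K_\infty$ is not a translate of $\oK$.

Finally, suppose that $K_{t_j}-t_jv-p_j\to\oK$ with $t_j\to\infty$. The $z$-component of $p_j$ must tend to zero, and all our bodies are invariant under translations of $\R^n$ orthogonal to $\supp\mu$. So we may assume that $p_j$ lies in the span of $\supp\mu$. The previous paragraph excludes a bounded subsequence, so $|p_j|\to\infty$.

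A subsequence of $\oK-p_j$ converges to a body between $\oK+\varepsilon v$ and $\oK-\varepsilon v$. Thus $u_\mu(p_j)$ is bounded, and the limit is a flying wing with asymptotic cone $\cC$. Its measure must have the same support as $\mu$. On the other hand, boundedness of $u_\mu(p_j)$ forces $m=0$ in \eqref{eq:face}, so that support spans a space of smaller dimension. This contradiction completes the proof.
\end{proof}

\end{document}
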